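\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{df}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Bad}{Bad}

\begin{document}

\title{Anderson localisation in analytic ensembles\\ of quasiperiodic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study quasiperiodic Schr\"odinger operators on $\ZZ^d$ with a prescribed Diophantine frequency and a hull function given by a Gaussian Fourier series on $\TT^\nu$, for arbitrary $d$ and $\nu$. Chulaevsky and Sodin proved localisation when the variances of the coefficients decay no faster than a stretched exponential, a condition which excludes analytic hulls. We allow doubly exponential decay. For almost every hull we obtain spectral and dynamical localisation at every sufficiently large coupling, with an asymptotically optimal decay rate of the eigenfunctions. In particular, for each Diophantine frequency, localisation at strong coupling is prevalent among analytic hulls on a torus of any dimension. The main new ingredient is a Wegner estimate for eigenfunctions with few peaks, which does not require local non-determinism.
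\end{abstract}

\section{Introduction}

Fix $d,\nu\ge1$. We use the $\ell_1$ norm $\|\cdot\|$ on $\ZZ^d$, and the $\ell_\infty$ distance on $\TT^\nu=(\RR/\ZZ)^\nu$. A continuous hull function $v:\TT^\nu\to\RR$, a $\nu\times d$ frequency matrix $\alpha$, a phase $\omega\in\TT^\nu$ and a coupling $g>0$ determine the operator
\begin{equation}\label{eq:H}
(H(\omega;g)f)(x)=\sum_{\|y-x\|=1}f(y)+g\,v(\omega+\alpha x)f(x)
\end{equation}
on $\ell_2(\ZZ^d)$. We are concerned with Anderson localisation, i.e.\ pure point spectrum with exponentially decaying eigenfunctions, when $g$ is large and $\alpha$ is a given matrix satisfying
\begin{equation}\label{eq:dioph}
\dist(\alpha x,\ZZ^\nu)\ge c\|x\|^{-A}~,\quad x\in\ZZ^d\setminus\{0\}~,
\end{equation}
for some $A,c>0$.

For $\nu=1$ this problem is well understood. Cosine-like hulls on $\ZZ$ were treated in \cite{Sin,FSW,J}, and pure point spectrum for analytic hulls was proved in \cite{El}. Recently, Cao, Shi and Zhang \cite{CSZ} established localisation on $\ZZ^d$ for every non-constant analytic $v:\TT\to\RR$, every Diophantine frequency and almost every phase; a dynamical approach is developed in \cite{WYZ,LWYZ}. For monotone hulls, see \cite{JLSt} and the references there.

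For $\nu\ge2$, localisation for analytic hulls is known from \cite{BG,BGS2,Bou,JLS}. In these works the resonances are eliminated by discarding a set of frequencies, which depends on the other parameters and has no arithmetic description. To our knowledge, localisation at a prescribed Diophantine frequency has not been established for $\nu\geq 2$ even for typical analytic hulls.

One can keep the frequency fixed by varying the hull instead, as in \cite{C11,C14}; see also \cite{Chan}. The closest predecessor of the present paper is the work of Chulaevsky and Sodin \cite{CS}, who considered the case $v_0=0$ of the ensemble
\begin{equation}\label{eq:v}
v(\omega,\theta)=v_0(\omega)+\sum_{\ell\in\ZZ^\nu}\frac{a_\ell\cos2\pi\langle\ell,\omega\rangle+b_\ell\sin2\pi\langle\ell,\omega\rangle}{\sqrt{W(\ell)}}~.
\end{equation}
Here $\theta=(a_\ell,b_\ell)_\ell$ is a family of independent standard Gaussian variables, $W>0$ is a weight, and $v_0$ is deterministic. Write $|\ell|=\max_s|\ell_s|$. Theorem~1 of \cite{CS} assumes that
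\begin{equation}\label{eq:CS}
c|\ell|^{\nu+\delta}\le W(\ell)\le Ce^{C|\ell|^\zeta}~,\qquad (A+1)\zeta<1~.
\end{equation}
It states that, on a $g$-dependent event of probability tending to one as $g\to\infty$, the operator has for almost every $\omega$ pure point spectrum with eigenfunctions $O(e^{-\|x\|})$. The proof rests on local non-determinism: $v(\omega)$ remains random when $v$ is known outside a neighbourhood of $\omega$. No analytic process has this property. We show that it is not needed, and that the upper bound in (\ref{eq:CS}) can be raised by a whole exponential.

\begin{thm}\label{t}
Let $v_0$ be H\"older continuous, let $\alpha$ satisfy (\ref{eq:dioph}), and assume that
\begin{equation}\label{eq:W}
c(1+|\ell|)^{\nu+\delta}\le W(\ell)\le C\exp\exp(C|\ell|^\zeta)~,\qquad A\zeta<1~,
\end{equation}
for some $c,C,\delta,\zeta>0$. Then almost every hull (\ref{eq:v}) has the following property. For each $\tau\in(0,1)$ there exists $g_0=g_0(v,\alpha,\tau)$ such that, for every $g\ge g_0$,
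\begin{enumerate}
\item[(a)] for almost every $\omega$, the spectrum of $H(\omega;g)$ is pure point and every eigenfunction $\psi$ satisfies
\[ \limsup_{\|x\|\to\infty}\frac{\log|\psi(x)|}{\|x\|}\le-(1-\tau)\log g~;\]
\item[(b)] for every $p>0$,
\[ \int_{\TT^\nu}\sum_{x\in\ZZ^d}\|x\|^p\,\sup_{t\in\RR}\big|\langle\delta_x,e^{-itH(\omega;g)}\delta_0\rangle\big|\,d\omega<\infty~.\]
\end{enumerate}
\end{thm}

A hull with this property will be called \emph{localising}. If $W(\ell)\le Ce^{C|\ell|^s}$ for some $s$, however large, then the upper bound in (\ref{eq:W}) holds with every $\zeta>0$, and $A$ is unrestricted. This covers the analytic ensembles $W=e^{h|\ell|}$ and the entire ensembles $W=e^{h|\ell|^2}$, $h>0$.

Recall from \cite{HSY} that a Borel subset $\mathcal G$ of a Banach space is \emph{prevalent} if some compactly supported probability measure gives full mass to every translate of $\mathcal G$. Prevalent sets are dense.

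\begin{cor}\label{c}
Let $\alpha$ satisfy (\ref{eq:dioph}) with some $A$. Let $\mathcal X$ be one of the spaces $C^\kappa(\TT^\nu)$, $0<\kappa<\infty$, or the space of real-analytic functions on $\TT^\nu$ with a bounded holomorphic extension to a fixed strip. Then the localising hulls contain a prevalent subset of $\mathcal X$.
\end{cor}

\begin{rmk}
Theorem~\ref{t} contains Theorem~1 of \cite{CS}. Apart from the range of weights, it allows an arbitrary background $v_0$, and one exceptional set of hulls serves for all $g\ge g_0$. (Dynamical localisation under (\ref{eq:CS}) is mentioned in \cite{CS} without proof.) On the other hand, our result says nothing about an individual hull, or about trigonometric polynomials of bounded degree. For analytic hulls with $\nu=1$, localisation is already known for all non-constant $v$ by \cite{CSZ}.
\end{rmk}

\begin{rmk}
The rate in (a) is asymptotically optimal. Let $K=4d+2g\|v\|_\infty$. The eigenvalue equation at $x+e_1$ yields a site $x'$ with $x_1'\ge x_1+1$ and $|\psi(x')|\ge|\psi(x)|/K$. Iterating, we see that the upper limit in (a) is at least $-\log K$.
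\end{rmk}

We obtain Theorem~\ref{t} by combining two statements. Proposition~\ref{p:loc} derives localisation from a Wegner estimate which is required only for eigenfunctions with few peaks. Proposition~\ref{p:weg} proves this estimate for the ensemble (\ref{eq:v}).

\paragraph{A localisation criterion}
Let $T$ be an action of $\ZZ^d$ on $\TT^\nu$ preserving the Lebesgue measure, such that
\begin{align*}
&\textbf{(UPA)}_A& &\dist(T^x\omega,\omega)\ge c\|x\|^{-A}~,\quad x\ne0~,\\
&\textbf{(LIP)}& &\dist(T^x\omega,T^x\omega')\le C(1+\|x\|)^{C}\dist(\omega,\omega')~,
\end{align*}
for all $\omega,\omega'$. From now on, $\omega+\alpha x$ in (\ref{eq:H}) is replaced with $T^x\omega$. It is convenient to divide the operator by $g=1/\eps$, so we put
\[ (H^\eps(\omega)f)(x)=\eps\sum_{\|y-x\|=1}f(y)+v(T^x\omega)f(x)~,\qquad 0\le\eps\le1~.\]
A \emph{box} is a product of $d$ finite non-empty intervals of $\ZZ$. The restriction of an operator $H$ to $\ell_2(B)$ is denoted $H_B$.

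\begin{df}
A real unit vector $\psi\in\ell_2(B)$ is \emph{$n$-modal} if there is a set of peaks $P\subset B$, $1\le\#P\le n$, such that $|\psi(x)|\le e^{-\dist(x,P)}$ for all $x\in B$. The set of eigenvalues of $H_B$ which have an $n$-modal eigenvector is denoted $\sigma_n(H_B)$.
\end{df}

The name extends the term ``unimodal'' of \cite{C14}. Given $\beta\in(0,1)$, set
\[ n_L=\lfloor(\log L)^\beta\rfloor~,\qquad \rho_L=\exp\big(-(\log L)^{1+\beta}\big)~.\]
We impose the following condition on a random element $v$ of $C(\TT^\nu)$.

\medskip\noindent$\textbf{(WEG)}_\beta$\quad For every $k\ge1$ and $\xi>0$, the following holds for all sufficiently large $L$. Let $B_1,\dots,B_k$ be boxes of diameter at most $L$, and let $\omega_1,\dots,\omega_k$ be phases such that
\begin{equation}\label{eq:sep}
\dist(T^x\omega_i,T^y\omega_{i'})\ge\rho_L\qquad(i\ne i',\ x\in B_i,\ y\in B_{i'})~.
\end{equation}
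Then for all $\eps\in[0,1]$, $E_1,\dots,E_k\in\RR$ and $\eta>0$,
\begin{equation}\label{eq:weg}
\PP\Big\{\forall i\ \ \dist\big(E_i,\sigma_{n_L}(H^\eps_{B_i}(\omega_i))\big)\le\eta\Big\}\le\eta^ke^{L^\xi}~.
\end{equation}

\begin{prop}\label{p:loc}
Assume $\textbf{\em(UPA)}_A$ and $\textbf{\em(LIP)}$, and let $\kappa,\beta\in(0,1)$. There is a Borel set $\mathcal G\subset C(\TT^\nu)$, depending only on $T,\kappa,\beta$, such that
\begin{enumerate}
\item[(1)] a random hull which is almost surely $\kappa$-H\"older and satisfies $\textbf{\em(WEG)}_\beta$ lies in $\mathcal G$ almost surely;
\item[(2)] every $v\in\mathcal G$ is localising.
\end{enumerate}
\end{prop}

The proof establishes two assertions by a joint induction on the scale, for all phases at once. If the number of resonances is bounded at the preceding scales, then all eigenvectors at scale $L$ are $n_L$-modal. The estimate (\ref{eq:weg}) then applies to the whole spectrum, and bounds the number of resonances at scale $L$.

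\paragraph{A Wegner estimate for Gaussian hulls}

\begin{prop}\label{p:weg}
Assume $\textbf{\em(UPA)}_A$ and (\ref{eq:W}). Then, for any continuous $v_0$, the process (\ref{eq:v}) satisfies $\textbf{\em(WEG)}_\beta$ whenever $\beta\in(0,1)$ and $(\beta+A(1+3\beta))\zeta<1$.
\end{prop}

The gain over (\ref{eq:CS}) has the following origin. The usual Wegner argument varies the potential at each site of $B_i$ separately, and this calls for harmonics of order $L^A$. To move the eigenvalues of $n_L$-modal eigenvectors independently of one another, it suffices to control the potential within distance about $\log L$ from the peaks. Harmonics of order about $(\log L)^A$ are enough for that.

\paragraph{Proof of Theorem~\ref{t} and Corollary~\ref{c}.}
The action $T^x\omega=\omega+\alpha x$ satisfies $\textbf{(UPA)}_A$ and $\textbf{(LIP)}$. Let $\delta'=\min(\delta/2,1)$. By the lower bound on $W$, the increments of $v-v_0$ have variance
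\[ \sum_\ell\frac{4\sin^2\pi\langle\ell,\omega-\omega'\rangle}{W(\ell)}\le C'\dist(\omega,\omega')^{\delta'}~.\]
As these increments are Gaussian, the Kolmogorov--Chentsov theorem shows that $v$ is almost surely $\kappa$-H\"older for some $\kappa>0$. Since $A\zeta<1$, Proposition~\ref{p:weg} applies with a small $\beta$, and Proposition~\ref{p:loc} yields the theorem.

For the corollary, take $W(\ell)=e^{|\ell|^2}$ and $\zeta<1/A$, fix $\beta$ as above, and fix a H\"older exponent such that $\mathcal X$ embeds continuously in the corresponding H\"older space. The random series in (\ref{eq:v}) converges absolutely in $\mathcal X$ almost surely, so its law $\mu$ is a Radon measure on $\mathcal X$. The set $\mathcal G$ does not depend on $v_0$, hence $\mu(\mathcal G\cap\mathcal X-v_0)=1$ for every $v_0\in\mathcal X$. It remains to condition $\mu$ on a compact set of positive measure.\qed

\begin{rmk}
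The same proof gives Theorem~\ref{t} and Corollary~\ref{c} for every action satisfying $\textbf{(UPA)}_A$ and $\textbf{(LIP)}$; ergodicity is not used. An example is the skew-shift $(\omega_1,\omega_2)\mapsto(\omega_1+\alpha,\omega_2+\omega_1)$ with any Diophantine $\alpha$. For a given analytic hull, localisation for the skew-shift was proved in \cite{BGS1} after an exclusion of frequencies.
\end{rmk}

\section{Multiscale analysis: Proof of Proposition~\ref{p:loc}}

We use multiscale analysis \cite{FS} in its variable-energy form \cite{DK}. The idea of bounding the number of resonances uniformly in the phase, with the help of a net, is taken from \cite{C11,CS}. Information on eigenfunctions is carried through the induction also in \cite{Sin,FSW,Chan,EK}, in other settings. What we need here is a bound on the number of peaks. Section~\ref{s:ind} is deterministic, and its hypotheses are verified in Section~\ref{s:res}.

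\subsection{Induction on scales}\label{s:ind}

Let $H=\eps\Delta+V$, where $\Delta$ is the adjacency operator of $\ZZ^d$ and $V$ is a fixed bounded real potential. The parameters are integers $J,\gamma,L_0\ge2$ and a real number $m\ge2$. Put
\[ L_{j+1}=L_j^\gamma~,\qquad m_j=m(1+L_j^{-1/4})~,\qquad \eta_L=\exp(-L^{1/(2\gamma)})~,\]
so that $\eta_{L_{j+1}}=e^{-\sqrt{L_j}}$. Throughout this subsection we assume that
\begin{equation}\label{eq:stand}
L_0\ge L_*(d,J,\gamma)~,\qquad 0\le\eps\le e^{-m_0-L_0}~,
\end{equation}
where $L_*$ is sufficiently large and does not depend on $m$.

\begin{df}
A box $B$ is \emph{$(E,L)$-resonant} if $\diam B\le L$ and $\dist(E,\sigma(H_B))\le\eta_L$. We introduce two conditions.
\begin{itemize}
\item[$(\mathrm R_j)$] For no $E\in\RR$ are there $J$ pairwise disjoint $(E,L_j)$-resonant boxes whose union has diameter at most $L_{j+1}^2$. For $j=0$, only one-point boxes are considered.
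\item[$(\mathrm D_j)$] For no $E\in\RR$ does the ball $\{\|x\|\le L_{j+1}^2\}$ contain two disjoint $(E,L_j)$-resonant boxes.
\end{itemize}
\end{df}

\begin{prop}\label{p:msa}
Assume (\ref{eq:stand}).
\begin{enumerate}
\item[(a)] Let $j\ge1$, and suppose that $(\mathrm R_i)$ holds for $i<j$. If $\Lambda$ is a box with $\diam\Lambda\le L_j$, then every real unit eigenvector of $H_\Lambda$ is $J^j$-modal.
\item[(b)] Suppose that $(\mathrm R_j)$ holds for all $j$, and $(\mathrm D_j)$ for all large $j$. Then the spectrum of $H$ is pure point, and every eigenfunction satisfies $\limsup_{\|x\|\to\infty}\|x\|^{-1}\log|\psi(x)|\le-m$.
\item[(c)] In the setting of (b), let $j\ge1$ be such that $(\mathrm D_j)$ holds. Then
\[ \sup_t|\langle\delta_x,e^{-itH}\delta_0\rangle|\le e^{-\sqrt{L_j}}\quad\text{for}\quad L_j<\|x\|\le L_{j+1}~.\]
\end{enumerate}
\end{prop}

The proof uses two lemmata, in which $E\in\RR$ is fixed and $\Lambda$ is either a box or $\ZZ^d$.

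\begin{df}
A site $x\in\Lambda$ is \emph{$j$-regular in $\Lambda$} if
\begin{equation}\label{eq:reg}
|u(x)|\le e^{-2\sqrt{L_j}}\max_{z\in\Lambda,\ \|z-x\|\le L_j}e^{-m_j\|z-x\|}|u(z)|
\end{equation}
for every $u:\Lambda\to\mathbb C$ such that $(H_\Lambda-E)u$ vanishes at all sites within distance $L_j$ from $x$. Otherwise $x$ is \emph{$j$-singular}.
\end{df}

Let $Q_0(x)=\{x\}$. For $j\ge1$, let $Q_j(x)=x+[-s_j,s_j]^d$ with $s_j=\lfloor L_j/2d\rfloor$. This cube has diameter at most $L_j$, and it is disjoint from $Q_j(y)$ if $\|x-y\|>L_j$.

\begin{lemma}\label{l:reg}
Let $j\ge0$, and suppose that $(\mathrm R_i)$ holds for $i<j$.
\begin{enumerate}
\item[(1)] If $x\in\Lambda$ and $\Lambda\cap Q_j(x)$ is not $(E,L_j)$-resonant, then $x$ is $j$-regular in $\Lambda$.
\item[(2)] Suppose that $(\mathrm R_j)$ holds as well, and let $X\subset\Lambda$, $\diam X\le6L_{j+1}$. Then there is $P\subset X$ with $\#P\le J-1$ such that each site of $X$ which is $j$-singular in $\Lambda$ lies within distance $L_j$ from $P$. For $j=0$, each such site lies in $P$.
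\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $j$. If $|V(x)-E|>\eta_{L_0}$, the equation at $x$ bounds $|u(x)|$ by $2d\eps\eta_{L_0}^{-1}$ times the maximum of $|u|$ over the neighbours of $x$. By (\ref{eq:stand}), $2d\eps\eta_{L_0}^{-1}\le e^{-m_0-2\sqrt{L_0}}$. This proves (1) for $j=0$.

Next, (1) implies (2) for the same $j$. Let $P$ be a maximal set of $j$-singular sites of $X$ with pairwise distances greater than $L_j$; for $j=0$, take all of them. The boxes $\Lambda\cap Q_j(p)$, $p\in P$, are disjoint and resonant, and their union has diameter at most $6L_{j+1}+L_j\le L_{j+1}^2$. Hence $\#P<J$.

It remains to deduce (1) for $j+1$ from (2) for $j$. Write $L=L_j$ and $L'=L_{j+1}$. Suppose that $B=\Lambda\cap Q_{j+1}(x)$ is not $(E,L')$-resonant, so that $G=(H_B-E)^{-1}$ satisfies $\|G\|\le e^{\sqrt L}$. We first show that
\begin{equation}\label{eq:green}
|G(y,x)|\le\exp\big(\sqrt L-m_j(\|y-x\|-6JL)\big)~,\quad y\in B~.
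\end{equation}
Apply (2) with $B$ in place of both $\Lambda$ and $X$, and add the point $x$ to the resulting set $P$. Now $\#P\le J$. Define
\[ I=\bigcup_{p\in P}\big[\|p-x\|-3L,\ \|p-x\|+3L\big]~,\qquad\phi(y)=\mes\big([0,\|y-x\|]\setminus I\big)~.\]
The function $\phi$ is $1$-Lipschitz, and $\phi(y)\ge\|y-x\|-6JL$. Let $w=G\delta_x$ and $M=\max_Be^{m_j\phi}|w|>0$. For (\ref{eq:green}) it suffices to prove that $M\le e^{\sqrt L}$.

Let $z\in B$ with $\dist(z,P)>L$. Then $z$ is $j$-regular in $B$, and $(H_B-E)w=\delta_x$ vanishes within distance $L$ from $z$. By (\ref{eq:reg}) and the Lipschitz property of $\phi$,
\begin{equation}\label{eq:free}
e^{m_j\phi(z)}|w(z)|\le e^{-2\sqrt L}M~.
\end{equation}
Therefore $M$ is attained at a site $y$ with $\dist(y,P)\le L$. The number $\|y-x\|$ lies in the interior of a connected component $[a,b]$ of $I$. If $a\le0$, then $\phi(y)=0$ and $M=|w(y)|\le e^{\sqrt L}$, as required.

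Suppose that $a>0$, and let $U=\{z\in B:a<\|z-x\|<b\}$. Then $y\in U$ and $x\notin U$, so
\[ \big((H_B-E)(1_Uw)\big)(z')=\eps\sum_{z\in B,\ \|z-z'\|=1}\big(1_U(z)-1_U(z')\big)w(z)~.\]
Each $z$ which contributes to this sum has $\|z-x\|\in\{a,a+1,b-1,b\}$. Hence $\phi(z)=\phi(y)$. Also $\dist(z,P)\ge3L-1>L$, because $a$ and $b$ are at distance at least $3L$ from all the numbers $\|p-x\|$. By (\ref{eq:free}), $|w(z)|\le e^{-2\sqrt L}|w(y)|$. Consequently,
\[ |w(y)|\le\|1_Uw\|_2\le\|G\|\cdot2d\sqrt{\#B}\,e^{-2\sqrt L}|w(y)|\le2d(L'+1)^{d/2}e^{-\sqrt L}|w(y)|<|w(y)|~.\]
This contradiction proves (\ref{eq:green}).

Now let $(H_\Lambda-E)u$ vanish on $B$. Then $u(x)=-\eps\sum G(x,y)u(z)$, where the sum is over adjacent pairs $y\in B$, $z\in\Lambda\setminus B$. There are at most $2d(L'+1)^d$ such pairs, and in each of them $L'/2d\le\|z-x\|\le L'$. Since $G$ is symmetric and $m_j\le2m$, (\ref{eq:green}) gives
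\[ |u(x)|\le e^{15JmL}\max_ze^{-m_j\|z-x\|}|u(z)|~,\]
with $z$ ranging over these pairs. Finally, $L\le\sqrt{L'}$, and therefore
\[ (m_j-m_{j+1})\|z-x\|\ge\frac m2L^{-1/4}\,\frac{L'}{2d}\ge\frac m{4d}(L')^{7/8}\ge15JmL+2\sqrt{L'}~.\]
Thus $x$ is $(j+1)$-regular in $\Lambda$.
\end{proof}

\begin{lemma}\label{l:ball}
Let $(H_\Lambda-E)u=0$ on $\Lambda$, let $x\in\Lambda$ and $s>0$. If all $z\in\Lambda$ with $\|z-x\|<s$ are $j$-regular in $\Lambda$, then
\[ |u(x)|\le e^{-ms}\max_{z\in\Lambda,\ \|z-x\|\le s+L_j}|u(z)|~.\]
\end{lemma}

\begin{proof}
Consider the maximum of $e^{-m\|z-x\|}|u(z)|$ over $\|z-x\|\le s+L_j$. If it is positive, then by (\ref{eq:reg}) and the triangle inequality it cannot be attained at a site with $\|z-x\|<s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:msa}]
(a) Let $\psi$ be a real unit eigenvector of $H_\Lambda$ with eigenvalue $E$. We construct sets $P_j\subset P_{j-1}\subset\dots\subset P_0\subset\Lambda$, starting with an arbitrary one-point set $P_j$. Given $P_{i+1}$, apply Lemma~\ref{l:reg}(2) at scale $i$ to each of the sets
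\[ \{z\in\Lambda:\|z-p\|\le3L_{i+1}\}~,\quad p\in P_{i+1}~,\]
and add the resulting points to $P_{i+1}$ to form $P_i$. Then $\#P_i\le J\,\#P_{i+1}$, whence $\#P_0\le J^j$.

Let $x\in\Lambda\setminus P_0$, and let $i\ge0$ be the least index such that $\dist(x,P_{i+1})\le2L_{i+1}$. This inequality holds for $i=j-1$. Put $s=\dist(x,P_i)$. Then $0<s\le2L_{i+1}$, and, if $i\ge1$, also $s>2L_i$ by minimality. A site $z\in\Lambda$ with $\|z-x\|<s/2$ lies within distance $3L_{i+1}$ from $P_{i+1}$, and $\dist(z,P_i)>s/2$. By the construction of $P_i$, it is $i$-regular. Lemma~\ref{l:ball} yields
\[ |\psi(x)|\le e^{-ms/2}\le e^{-s}\le e^{-\dist(x,P_0)}~.\]

(b) By Schnol's lemma \cite{Ber}, the spectral measures of $H$ are carried by the set of $E$ for which $H\psi=E\psi$ has a non-zero polynomially bounded solution. It suffices to prove the decay estimate for every such solution: then all these $E$ are eigenvalues, and they form a countable set.

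Choose $x_*$ with $\psi(x_*)\ne0$. The right-hand side of (\ref{eq:reg}) for $u=\psi$ and $x=x_*$ tends to zero as $j\to\infty$. Hence, for large $j$, the site $x_*$ is $j$-singular in $\ZZ^d$, and $Q_j(x_*)$ is $(E,L_j)$-resonant by Lemma~\ref{l:reg}(1). By $(\mathrm D_j)$ and the same lemma, for large $j$ all sites with $2L_j<\|z\|\le2L_{j+1}^{3/2}$ are $j$-regular. If $L_j^{3/2}\le\|x\|<L_{j+1}^{3/2}$, Lemma~\ref{l:ball} applies with $s=\|x\|-2L_j$, and gives
\[ \log|\psi(x)|\le-m\big(\|x\|-2\|x\|^{2/3}\big)+O(\log\|x\|)~.\]

(c) We use a standard argument, cf.\ \cite{GK}. Let $(\psi_a)$ be an orthonormal basis of eigenfunctions. By $(\mathrm D_j)$ and Lemma~\ref{l:reg}(1), at each energy one of the sites $0,x$ is $j$-regular in $\ZZ^d$. Therefore
\[ |\psi_a(0)\psi_a(x)|\le e^{-2\sqrt{L_j}}\sum_{\|z\|\le L_j}\big(|\psi_a(z)\psi_a(x)|+|\psi_a(0)\psi_a(x+z)|\big)~.\]
Since $\sum_a|\psi_a(y)\psi_a(y')|\le1$ for all $y,y'$, we get
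\[ \sum_a|\psi_a(0)\psi_a(x)|\le2(2L_j+1)^de^{-2\sqrt{L_j}}\le e^{-\sqrt{L_j}}~.\qedhere\]
\end{proof}

\subsection{Exclusion of resonances, and Proof of Proposition~\ref{p:loc}}\label{s:res}

Let $J=\lceil2\nu/\kappa\rceil+3$ and $\gamma=\lceil J^{1/\beta}\rceil$. Since $\log L_j=\gamma^j\log L_0\geq\gamma^j$, this choice ensures that
\begin{equation}\label{eq:peaks}
J^j\le n_{L_j}~,\quad j\ge0~.
\end{equation}

For a large integer $L$, write $\eta=\eta_L$. Let $\mathcal F_L$ be the family of boxes of diameter at most $L$ contained in $\{\|x\|\le L^{2\gamma}\}$. Let $\mathcal N_1$ be an $\eta^{2/\kappa}$-net in $\TT^\nu$ with at most $(2\eta^{-2/\kappa})^\nu$ points, and let
\[ \mathcal N_2=\eta\ZZ\cap[0,1]~,\qquad\mathcal N_3=\eta\ZZ\cap[-2L,2L]~.\]
Call two phases $\omega_1,\omega_2$ \emph{$L$-separated} if $\dist(T^x\omega_1,T^y\omega_2)\ge\rho_L$ whenever $\|x\|,\|y\|\le L^{2\gamma}$. As $T$ preserves the measure,
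\begin{equation}\label{eq:nonsep}
\mes\{(\omega_1,\omega_2)\text{ not $L$-separated}\}\le(3L^{2\gamma})^{2d}(2\rho_L)^\nu~.
\end{equation}
Define
\[ \Res_L(B,\omega,\eps,E)=\Big\{v\in C(\TT^\nu):\dist\big(E,\sigma_{n_L}(H^\eps_B(\omega))\big)\le(2d+3)\eta\Big\}~,\]
and introduce the following sets of hulls.
\begin{itemize}
\item $\Bad_L$ is the union of the sets $\bigcap_{i=1}^J\Res_L(B_i,\omega,\eps,E)$ over $(\omega,\eps,E)\in\mathcal N_1\times\mathcal N_2\times\mathcal N_3$ and pairwise disjoint $B_1,\dots,B_J\in\mathcal F_L$.
\item $\Bad_L(\omega_1,\omega_2)$ is the union of the sets
\[ \bigcap_{i=1,2}\big(\Res_L(B_i,\omega_i,\eps,E_i)\cap\Res_L(B_i',\omega_i,\eps,E_i)\big)\]
over $\eps\in\mathcal N_2$, $E_1,E_2\in\mathcal N_3$, and $B_i,B_i'\in\mathcal F_L$ with $B_i\cap B_i'=\varnothing$.
\item $\Bad_L'$ consists of those $v$ for which the $L$-separated pairs $(\omega_1,\omega_2)$ with $v\in\Bad_L(\omega_1,\omega_2)$ have measure greater than $\eta^{1/4}$.
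\end{itemize}
We use two phases in order to pay for the union over $\eps$; this allows us to treat all large couplings simultaneously. The condition $v\in\Res_L(B,\omega,\eps,E)$ is closed in $(v,\omega)$, so all these sets are Borel. Let $\mathcal G$ be the set of $\kappa$-H\"older hulls which belong to $\Bad_L\cup\Bad_L'$ for only finitely many $L$.

\begin{proof}[Proof of part (1)]
For large $L$ we have $c(2L^{2\gamma})^{-A}\ge\rho_L$. By $\textbf{(UPA)}_A$, disjoint boxes from $\mathcal F_L$ with a common phase then satisfy (\ref{eq:sep}). So do boxes from $\mathcal F_L$ with $L$-separated phases. Apply (\ref{eq:weg}) with $\xi=1/(4\gamma)$, for which $e^{L^\xi}=\eta^{-o(1)}$. Since $\#\mathcal F_L=L^{O(1)}$, we obtain for large $L$ and all $L$-separated $\omega_1,\omega_2$
\[ \PP(\Bad_L)\le\eta^{J-2\nu/\kappa-2-o(1)}\le\eta^{1/2}~,\qquad\PP(\Bad_L(\omega_1,\omega_2))\le\eta^{4-3-o(1)}\le\eta^{1/2}~.\]
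By Fubini's theorem and Markov's inequality, $\PP(\Bad_L')\le\eta^{1/4}$. The series $\sum_L\eta_L^{1/4}$ converges, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{proof}[Proof of part (2)]
Fix $v\in\mathcal G$ and $\tau\in(0,1)$. Choose $L_0\ge\max(L_*,(2/\tau)^4,\|v\|_{C^\kappa})$ so large that $v\notin\Bad_L\cup\Bad_L'$ for all $L\ge L_0$, and that the elementary inequalities below hold for $L\ge L_0$. Put $\eps_0=e^{-4-L_0}$. Then (\ref{eq:stand}) holds with $m=2$ for all $\eps\in[0,\eps_0]$.

We start with an observation on rounding. Let $L\ge L_0$ and $\eps\le\eps_0$, and let $B\in\mathcal F_L$ be $(E,L)$-resonant for $H^\eps(\omega)$. Then $|E|\le L+2d+1$. Let $E'\in\mathcal N_3$ and $\eps'\in\mathcal N_2$ be obtained by rounding $E$ and $\eps$ down, so that $\eps'\le\eps_0$. Let $\dist(\omega',\omega)\le\eta_L^{2/\kappa}$. By $\textbf{(LIP)}$,
\[ |v(T^x\omega')-v(T^x\omega)|\le L^{O(1)}\eta_L^2\le\eta_L~,\quad x\in B~.\]
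Hence $\dist(E',\sigma(H_B^{\eps'}(\omega')))\le(2d+3)\eta_L$. It follows that
\begin{equation}\label{eq:round}
v\in\Res_L(B,\omega',\eps',E')\quad\text{if all real unit eigenvectors of $H_B^{\eps'}(\omega')$ are $n_L$-modal.}
\end{equation}

First, we prove by induction on $j$ that $H^\eps(\omega)$ satisfies $(\mathrm R_j)$ for \emph{all} $\omega\in\TT^\nu$ and $\eps\in[0,\eps_0]$. Suppose that this is true at the preceding scales, but that $(\mathrm R_j)$ fails for some $\omega,\eps,E$ and boxes $B_1,\dots,B_J$. Translating the boxes and replacing $\omega$ with a point of its orbit, we may assume that they lie in $\mathcal F_L$, where $L=L_j$. Round $(\omega,\eps,E)$ as above to a point $(\omega',\eps',E')$ of $\mathcal N_1\times\mathcal N_2\times\mathcal N_3$. All real unit eigenvectors of $H^{\eps'}_{B_i}(\omega')$ are $n_L$-modal. For $j=0$ this is because the boxes are single points. For $j\ge1$ it follows from the induction hypothesis, Proposition~\ref{p:msa}(a) with $m=2$, and (\ref{eq:peaks}). By (\ref{eq:round}), $v\in\Bad_L$, a contradiction.

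Second, fix $\eps\le\eps_0$ and $j\ge1$, and let $L=L_j$. Let $\Omega_j$ be the closed set of phases for which $H^\eps(\omega)$ violates $(\mathrm D_j)$. By the first step and Proposition~\ref{p:msa}(a), the proviso in (\ref{eq:round}) is always met. Using (\ref{eq:round}) with $\omega'=\omega$, we see that $v\in\Bad_L(\omega_1,\omega_2)$ for all $\omega_1,\omega_2\in\Omega_j$. Since $v\notin\Bad_L'$, (\ref{eq:nonsep}) implies
\begin{equation}\label{eq:Omega}
(\mes\Omega_j)^2\le\eta_L^{1/4}+(3L^{2\gamma})^{2d}(2\rho_L)^\nu\le\rho_L^{1/2}~.
\end{equation}
By the Borel--Cantelli lemma, almost every $\omega$ satisfies $(\mathrm D_j)$ for all large $j$.

Finally, let
\[ g\ge g_0=\max\big(1/\eps_0,\ e^{2L_0/\tau},\ e^{2/(1-\tau)}\big)~,\qquad\eps=1/g~,\qquad m=(1-\tau)\log g~.\]
Then $m\ge2$ and $m_0\le(1-\tau/2)\log g\le\log g-L_0$, so (\ref{eq:stand}) holds with this $m$ too. The conditions $(\mathrm R_j)$ and $(\mathrm D_j)$ do not involve $m$. Thus Proposition~\ref{p:msa}(b) gives assertion (a) of Theorem~\ref{t} for $H(\omega;g)=gH^\eps(\omega)$. By Proposition~\ref{p:msa}(c) and (\ref{eq:Omega}), the integral in assertion (b) is at most
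\[ (3L_1)^{d+p}+\sum_{j\ge1}(3L_j^\gamma)^{d+p}\big(e^{-\sqrt{L_j}}+\rho_{L_j}^{1/4}\big)~.\]
This is finite, since $\rho_L$ decays faster than any power of $L$.
\end{proof}

\section{A Wegner estimate for Gaussian hulls}

Section~\ref{s:pencil} reduces a Wegner estimate to a lower bound on a Jacobian, which is required only on the event being estimated. Jacobians of eigenvalues are used for a related purpose in the decorrelation estimates of \cite{Klopp}. In Section~\ref{s:trig} we construct the perturbations of the hull which make the Jacobian large.

\subsection{Eigenvalues of matrix pencils}\label{s:pencil}

\begin{lemma}\label{l:pencil}
Let $X_1(t),\dots,X_k(t)$ be real symmetric matrices of size at most $N$, depending affinely on $t\in\RR^k$, and let $a,\eta>0$. Let $Z\subset\RR^k$ be a measurable set. Suppose that for each $t\in Z$ there are unit eigenvectors $\psi_i$ of $X_i(t)$, $1\le i\le k$, with eigenvalues in $[-\eta,\eta]$, such that
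\[ \Big|\det\big(\langle\psi_i,(\partial_{t_s}X_i)\psi_i\rangle\big)_{i,s=1}^k\Big|\ge a~.\]
Then $\mes Z\le N^{2k}(2\eta)^k/a$.
\end{lemma}

\begin{proof}
The number of distinct eigenvalues of $X_i(t)$ is the rank of the Hankel matrix $(\operatorname{tr}X_i(t)^{p+q})_{0\le p,q<N}$. Hence the set $U$ on which this number is maximal for every $i$ is the complement of a proper algebraic subset of $\RR^k$. In particular, $U$ is open and of full measure. Eigenvalues cannot split on $U$. Therefore the distinct eigenvalues $\lambda_{i,1}(t)<\lambda_{i,2}(t)<\cdots$ of $X_i(t)$ and the corresponding spectral projections $\Pi_{i,l}(t)$ are real-analytic there, and the multiplicities are locally constant. Differentiating $X_i\Pi_{i,l}=\lambda_{i,l}\Pi_{i,l}$ and multiplying by $\Pi_{i,l}$ on both sides, we find that
\[ \partial_{t_s}\lambda_{i,l}=\langle\psi,(\partial_{t_s}X_i)\psi\rangle\]
for every unit vector $\psi$ in the range of $\Pi_{i,l}$.

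Consequently, $Z\cap U$ is covered by the sets
\[ Z_F=\big\{t\in U:F(t)\in[-\eta,\eta]^k,\ |\det F'(t)|\ge a\big\}~,\]
where $F$ runs over the maps $(\lambda_{1,l_1},\dots,\lambda_{k,l_k})$. There are at most $N^k$ of them.

Fix $F$, and let $t_0\in Z_F$, $y=F(t_0)$. In a complex neighbourhood of $t_0$, the polynomial $\det(X_i(t)-y_i)$ equals a power of $\lambda_{i,l_i}(t)-y_i$ times a non-vanishing function. Since $F'(t_0)$ is invertible, $t_0$ is an isolated solution in $\mathbb C^k$ of the system
\[ \det(X_i(t)-y_i)=0~,\quad i=1,\dots,k~.\]
By B\'ezout's theorem \cite[\S12.3]{Ful}, a system of $k$ polynomial equations of degree at most $N$ has at most $N^k$ isolated solutions in $\mathbb C^k$. The area formula now gives
\[ a\mes Z_F\le\int_{Z_F}|\det F'(t)|\,dt=\int_{[-\eta,\eta]^k}\#\big(Z_F\cap F^{-1}(y)\big)\,dy\le N^k(2\eta)^k~.\]
It remains to sum over $F$.
\end{proof}

\subsection{Trigonometric polynomials with prescribed zeros}\label{s:trig}

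The degree of a trigonometric polynomial is the largest $|\ell|$ in its spectrum. The next lemma is a variant of the classical principle, going back to Ingham \cite{Ing}, that one can interpolate on an $h$-separated set using frequencies of size $O(1/h)$.

\begin{lemma}\label{l:trig}
Let $0<h\le1$ and $0<\rho\le1/2$. Let $Y\subset\TT^\nu$ be a set with pairwise distances at least $2h$, and let $\dist(\omega_*,Y)\ge\rho$. Then there is a real trigonometric polynomial $p$ of degree at most $5\nu/h$ such that
\[ p(\omega_*)=1~,\qquad p|_Y=0~,\qquad\|p\|_\infty\le\rho^{-2}~.\]
\end{lemma}

\begin{proof}
Let $M=\lceil4/h\rceil$ and
\[ K(\omega)=\prod_{s=1}^\nu\left(\frac{\sin\pi M\omega_s}{M\sin\pi\omega_s}\right)^{2\nu}~.\]
This is a trigonometric polynomial of degree $\nu(M-1)$, with $K(0)=1$ and
\[ 0\le K(\omega)\le\min\big(1,(2M\dist(\omega,0))^{-2\nu}\big)~.\]
The set $Y'=\{\omega_*\}\cup\{y\in Y:\dist(y,\omega_*)\ge h\}$ has pairwise distances at least $h$. By comparison of volumes, for $l\ge0$ at most $2^{(l+2)\nu}$ of its points lie at distance less than $2^lh$ from any given $\omega$. Hence
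\begin{equation}\label{eq:K}
\sum_{y\in Y',\ \dist(y,\omega)\ge h/2}K(\omega-y)\le\sum_{l\ge0}2^{(l+2)\nu}(2^lMh)^{-2\nu}\le2\cdot4^{-\nu}\le\frac12~.
\end{equation}
In particular, the matrix $(K(y'-y))_{y',y\in Y'}$ differs from the identity by at most $1/2$ in the $\ell_\infty$ operator norm. We can therefore choose real coefficients $|c_y|\le2$ so that
\[ p_0(\omega)=\sum_{y\in Y'}c_yK(\omega-y)\]
equals $1$ at $\omega_*$ and vanishes on the rest of $Y'$. At most one point of $Y'$ is omitted from the sum (\ref{eq:K}), so $\|p_0\|_\infty\le3$.

If $Y\subset Y'$, take $p=p_0$. Otherwise $Y\setminus Y'$ consists of a single point $y$. Choose a coordinate $s$ in which $y$ and $\omega_*$ are at distance at least $\rho$, and put
\[ p(\omega)=p_0(\omega)\,\frac{\sin^2\pi(\omega_s-y_s)}{\sin^2\pi(\omega_{*,s}-y_s)}~.\]
The denominator is at least $4\rho^2$, and the degree of $p$ is at most $\nu M\le5\nu/h$.
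\end{proof}

\subsection{Proof of Proposition~\ref{p:weg}}

Fix $k$ and $\xi$. Below, $L$ is large in terms of $k,\xi,\beta,d,\nu$ and the constants in $\textbf{(UPA)}_A$ and (\ref{eq:W}). Put
\[ n=n_L~,\quad\rho=\rho_L~,\quad N=(L+1)^d~,\quad r=(\log L)^{1+3\beta}~,\quad h=\frac c2(2r)^{-A}~,\]
where $c$ is the constant in $\textbf{(UPA)}_A$. Note that $\#B_i\le N$.

Choose sets $P_i\subset B_i$ with $1\le\#P_i\le n$, and points $x_i\in B_i$, for $i=1,\dots,k$. Let $\mathcal E$ be the event that each $H^\eps_{B_i}(\omega_i)$ has a real unit eigenvector $\psi_i$, with eigenvalue in $[E_i-\eta,E_i+\eta]$, such that
\[ |\psi_i(x)|\le e^{-\dist(x,P_i)}\quad(x\in B_i)~,\qquad\psi_i(x_i)^2\ge1/N~.\]
The event in (\ref{eq:weg}) is covered by at most $N^{k(n+1)}$ events of this form. We fix one of them, and may assume that it is not empty.

\medskip\noindent\emph{Choice of the perturbations.}
Fix $i$. For $i'\ne i$ and $y\in P_{i'}$, consider the set
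\[ Y=\{T^x\omega_{i'}:x\in B_{i'},\ \|x-y\|\le r\}~.\]
Its points are at pairwise distances at least $2h$ by $\textbf{(UPA)}_A$, and at distance at least $\rho$ from $\omega_*=T^{x_i}\omega_i$ by (\ref{eq:sep}). Lemma~\ref{l:trig} provides a polynomial $p_{i',y}$. Let
\[ q_i=\prod_{i'\ne i}\ \prod_{y\in P_{i'}}p_{i',y}^2~.\]
This is a deterministic trigonometric polynomial of degree at most $D=10\nu kn/h$. It satisfies $0\le q_i\le\rho^{-4kn}$ and $q_i(T^{x_i}\omega_i)=1$. Moreover, $q_i(T^x\omega_{i'})=0$ whenever $i'\ne i$, $x\in B_{i'}$ and $\dist(x,P_{i'})\le r$.

On $\mathcal E$, form the matrix
\[ S_{is}=\sum_{x\in B_i}q_s(T^x\omega_i)\,\psi_i(x)^2~,\quad 1\le i,s\le k~.\]
Since $q_i\ge0$, we have $S_{ii}\ge1/N$. For $s\ne i$, only the sites with $\dist(x,P_i)>r$ contribute, so
\[ 0\le S_{is}\le N\rho^{-4kn}e^{-2r}\le\frac1{2kN}~.\]
In the last step we used that $n\log(1/\rho)\le(\log L)^{1+2\beta}=o(r)$. By Gershgorin's theorem, all eigenvalues of $S$ have modulus at least $1/(2N)$. Thus
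\begin{equation}\label{eq:det}
|\det S|\ge(2N)^{-k}\quad\text{on }\mathcal E~.
\end{equation}
In particular, $q_1,\dots,q_k$ are linearly independent.

\medskip\noindent\emph{Integration over the coefficients.}
Let $\theta_D=(a_\ell,b_\ell)_{|\ell|\le D}$ and $\overline W=\max_{|\ell|\le D}W(\ell)$. Adding to $\theta_D$ the vector
\[ f_s=\Big(\sqrt{W(\ell)}\operatorname{Re}\hat q_s(\ell),\ -\sqrt{W(\ell)}\operatorname{Im}\hat q_s(\ell)\Big)_{|\ell|\le D}\]
adds $q_s$ to the hull (\ref{eq:v}). The vectors $f_s$ are linearly independent, and $\|f_s\|_2\le\overline W^{1/2}\rho^{-4kn}$ by Parseval's identity. Write $\theta_D=\theta^\perp+\sum_st_sf_s$, with $\theta^\perp$ orthogonal to all the $f_s$. Then
\[ v=\tilde v+\sum_{s=1}^kt_sq_s~,\]
where $t\in\RR^k$ is independent of $\tilde v$. The vector $t$ is Gaussian, and its covariance is the inverse of the Gram matrix of the $f_s$. By Hadamard's inequality, its density is at most $\prod_s\|f_s\|_2$.

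Condition on $\tilde v$, and apply Lemma~\ref{l:pencil} to the matrices $X_i(t)=H^\eps_{B_i}(\omega_i)-E_i$ and the set $Z$ of those $t$ for which $\mathcal E$ occurs. The derivative $\partial_{t_s}X_i$ is the operator of multiplication by $q_s(T^x\omega_i)$, so the determinant in the lemma is $\det S$. By (\ref{eq:det}),
\[ \PP(\mathcal E)\le\big(\overline W^{1/2}\rho^{-4kn}\big)^k\,N^{2k}(2\eta)^k(2N)^k~.\]
Summing over the choices of $P_i$ and $x_i$, we bound the probability in (\ref{eq:weg}) by
\begin{equation}\label{eq:final}
\eta^k\Big(4N^{n+4}\rho^{-4kn}\,\overline W^{1/2}\Big)^k~.
\end{equation}
The logarithm of $4N^{n+4}\rho^{-4kn}$ is $O((\log L)^{1+2\beta})$. Further,
\[ D^\zeta=O\big((\log L)^{(\beta+A(1+3\beta))\zeta}\big)=o(\log L)~,\]
so (\ref{eq:W}) gives $\log\overline W\le\log C+\exp(CD^\zeta)\le L^{o(1)}$. Hence (\ref{eq:final}) is at most $\eta^ke^{L^\xi}$ for large $L$.\qed

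\end{document}
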